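\documentclass[a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\mathrm{vol}}

\title{Linearization stability with causally restricted supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A solution of the linearized Einstein equations defines a cohomology class
with spacelike compact support, its Taub charge. This class vanishes if the
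solution is tangent to a family of exact solutions. We prove the converse on
every globally hyperbolic Einstein spacetime with a compact Cauchy surface, in
all dimensions $n\ge4$ and for every cosmological constant. The classical
theorem of Arms, Marsden and Moncrief assumes a slice of constant mean
curvature and zero cosmological constant. Our families are $C^1$ in the
parameter, and a smooth family exists exactly when there is no obstruction
through third order. The same statements hold for spacelike compact
perturbations of non-compact backgrounds with no everywhere causal Killing
field. As a first application, we replace the absence of Killing fields in
local gluing theorems by the absence of causal ones. As a second, we show that
a generic spatially compact Einstein spacetime has no local Killing fields,
with no restriction on the mean curvature.
\end{abstract}

\section{Introduction}\label{sec:intro}
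Much of the work on gravity as a gauge theory on curved
spacetime~\cite{fh,kh-causal,kh-calabi} concerns the Einstein equations
linearized about a globally hyperbolic background, with perturbations of
spacelike compact support. Khavkine~\cite{kh-causal} computed the relevant
cohomology groups on backgrounds of constant curvature, with a view to
studying non-linear theories through their linearizations about arbitrary
solutions. One of these groups measures how far the linearization can be
trusted. It consists of conserved spacelike compact sources modulo trivial
ones, and on any Einstein background it is dual to the space of Killing
fields~\cite{hintz}. The second order Einstein tensor of a linearized solution
defines a class in this group, the \emph{Taub charge}. This class must vanish
if the solution is tangent to a family of exact
solutions~\cite{moncrief2,kh-linstab}. The basic question is whether it is the
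only obstruction.

The question goes back to the 1970s~\cite{bd,fm,moncrief1,moncrief2}. Fischer,
Marsden and Moncrief~\cite{fmm} and Arms, Marsden and Moncrief~\cite{amm}
answered it positively, and showed that the solution space is locally a
quadratic cone, for four-dimensional Ricci-flat spacetimes with a compact
Cauchy surface of constant mean curvature. That hypothesis forces the Killing
fields to be tangent to the slice, except in the flat static case. Such slices
need not exist~\cite{cip}. Moreover, with a positive cosmological constant
there are Killing fields tangent to no Cauchy surface, as in the de~Sitter,
Nariai and Kerr--de~Sitter spacetimes. To our knowledge, the general case has
remained open. We prove that \emph{on every spatially compact Einstein
spacetime, a linearized solution is tangent to a $C^1$ family of exact
solutions if and only if its Taub charge vanishes} (Theorem~\ref{thm:main}).
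The method makes no use of a preferred slice. A Killing field that fails to be
causal at even one point assigns charges of both signs to short gravitational
waves, and such waves can be used to cancel the obstructions of higher order.

Section~\ref{sec:prelim} recalls the constraint equations and the Taub charge.
In Section~\ref{sec:reduction}, the constraints are reduced to finitely many
equations, with control of supports. Section~\ref{sec:comp} computes the
charges of wave packets, treats causal Killing fields and proves the main
theorem. Section~\ref{sec:notes} contains two applications.
Theorem~\ref{thm:glue} extends the local deformation theorems
of~\cite{cs,cd} to domains with Killing fields, provided none of them is
causal. It imposes no condition on charges and needs no adjustable family of
reference data. Theorem~\ref{thm:generic} shows that the Killing sheaf of a
generic spatially compact Einstein spacetime is zero. For compact slices,
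Beig, Chru\'sciel and Schoen~\cite{bcs} proved the genericity of data without
symmetries when the mean curvature is close to a constant.
Section~\ref{sec:discuss} lists what remains open.

Several ideas below come from earlier work. The use of the quadratic charges
of oscillating perturbations to cancel gluing obstructions is due to Czimek
and Rodnianski~\cite{cr}, and was developed by Mao, Oh and Tao~\cite{mot}.
They work near flat data, under a positivity condition on the charges. The
charge of a short wave goes back to Isaacson~\cite{isaacson}, and its negative
sign in an ergoregion to Friedman~\cite{friedman}. The passage from an
indefinite Hessian to a regular zero is familiar in control
theory~\cite[Ch.20]{agrachev}. Lemma~\ref{lem:inverse} is a version of the
solution operators of~\cite{mt,mot,imot}, and we include a short proof.

\section{Preliminaries}\label{sec:prelim}
Let $(M,g)$ be a connected globally hyperbolic spacetime of dimension
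$n=d+1\ge4$ that satisfies
\[
	E[g] := \mathrm{Ric}[g]-\tfrac12 R[g]\,g+\Lambda g=0 ,
\]
where $\Lambda\in\R$ is fixed. Let $\Sigma$ be a smooth spacelike Cauchy
surface with future unit normal $\nu$. Initial data are pairs $x=(\gamma,\pi)$
of a Riemannian metric on $\Sigma$ and a symmetric contravariant tensor
density, the ADM momentum. The \emph{constraint map} is
$\Phi(x)=(\mathcal H,\mathcal H_i)$, with
\begin{equation}\label{eq:constraints}
\begin{aligned}
	\mathcal H &= (\det\gamma)^{-1/2}
		\Big(\pi^{ij}\pi_{ij}-\frac{(\tr\pi)^2}{d-1}\Big)
		-(\det\gamma)^{1/2}(R[\gamma]-2\Lambda), \\
	\mathcal H_i &= -2\gamma_{ij}\nabla_k\pi^{jk}.
\end{aligned}
\end{equation}
It is paired with vector fields $\xi=N\nu+\beta$ along $\Sigma$ by
$\langle\xi,\Phi\rangle=\int(N\mathcal H+\beta^i\mathcal H_i)$. Smooth
solutions of $\Phi(x)=0$ are called \emph{vacuum data}. Let $x_0$ be the data
induced by $g$, and write
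\[
	\Phi(x_0+y)=Ly+\NL(y), \qquad \NL(y)=\Phi_2(y,y)+O(y^3),
\]
with $L$ linear and $\Phi_2$ symmetric bilinear.

Solutions of $L^*\xi=0$ are called \emph{Killing initial data} (KIDs). On a
connected open subset of $\Sigma$, they are exactly the restrictions of the
Killing fields of its domain of
dependence~\cite{moncrief1},~\cite[Prop.2.1, Rmk.1.2]{hintz}. A Killing field
on a connected set is determined by its $1$-jet at one point, and it is zero
if it vanishes on a piece of a hypersurface. We denote by $\K$ the
finite-dimensional space of KIDs on $\Sigma$. A KID is \emph{future causal} on
a set if $N\ge|\beta|$ at every point of that set.

Let $V$ be the space of smooth compactly supported solutions of $Lu=0$. For
$u,v\in V$ and $\xi\in\K$, put
\[
	B_\xi(u,v)=\langle\xi,\Phi_2(u,v)\rangle, \qquad Q_\xi(u)=B_\xi(u,u).
\]
We regard $B$ and $Q$ as maps with values in $\K^*$, and call $Q(u)$ the
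\emph{Taub charge} of $u$. Each $u\in V$ is induced by a spacelike compact
solution $h$ of the linearized Einstein equations. If
$E[g+\eps h]=\eps^2E^{(2)}[h]+O(\eps^3)$, then $E^{(2)}[h]$ is divergence free
and
\begin{equation}\label{eq:taub}
	Q_\xi(u)=-2\int_\Sigma E^{(2)}[h](\nu,\xi)\,\d\vol .
\end{equation}
Hence $Q$ and $B$, viewed as functions of linearized solutions, do not depend
on the Cauchy surface~\cite{moncrief2,fmm}. By~\cite[Thm.1.1]{hintz}, $Q(u)$
represents the class of $E^{(2)}[h]$ among conserved spacelike compact
sources, modulo linearized Einstein tensors of spacelike compact fields. In
constant curvature, $\K^*$ is the Calabi homology group
$HC_1^{\mathit{tlf}}(M,g)$ of~\cite[Sec.4.4]{kh-causal}.

We call $u\in V$ \emph{integrable} if there is a curve $x(\eps)$ of vacuum
data, defined near $\eps=0$ and equal to $x_0$ outside a fixed compact set,
with $x(0)=x_0$ and $x'(0)=u$. The curve is required to be $C^1$ with values
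in $C^\infty$. If it can be chosen smooth, we call $u$ \emph{smoothly
integrable}. The Cauchy problem translates these notions into the
corresponding ones for spacetime metrics~\cite{fm,fmm}.

A \emph{domain} $D\subseteq\Sigma$ is the closure of a connected, relatively
compact open set $\Omega$ with smooth, possibly empty, boundary. Let $\K_D$ be
the space of KIDs on $\Omega$ that are smooth up to the boundary, and let
$V_D$ consist of the elements of $V$ supported in $D$. On $V_D$, the maps $B$
and $Q$ are defined with values in $\K_D^*$. For $k\in\mathbb Z$, variations
$(h,p)$ of $(\gamma,\pi)$ are measured in $\X^k=H^{k+2}\oplus H^{k+1}$, and
values of $\Phi$ in $\Y^k=H^k$. A subscript $D$ indicates support in $D$.
Recall that $C_c^\infty(\Omega)$ is dense in $H^k_D$, and that the dual of
$H^k_D$ is the space $H^{-k}(\Omega)$ of
restrictions~\cite[App.B.2]{hormander}.

Finally, a \emph{regular zero} of a map into a finite-dimensional space is a
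zero at which the derivative is onto. It remains regular after restriction to
a suitable finite-dimensional subspace. There, a $C^1$-small perturbation of
the map has a regular zero nearby, and a $C^0$-small continuous perturbation
has a zero nearby, by Brouwer's theorem.

\section{Reduction to finite dimensions}\label{sec:reduction}
Fix a domain $D$. Choose a linear map $\psi\colon\K_D^*\to C_c^\infty(\Omega)$
with $\langle\xi,\psi(q)\rangle=q(\xi)$, and set
$\Pi f=\psi(\langle\cdot,f\rangle)$. Then $\Pi L=0$ on $\X^k_D$.

\begin{lem}\label{lem:inverse}
There is an operator $S$, bounded from $\Y^k_D$ to $\X^k_D$ for every $k$,
such that $LS=1-\Pi$. It has the form $S=S_0+S_1$, where $S_0$ is
pseudodifferential, of order $-2$ in its first component and $-1$ in its
second, and $S_1\colon\Y^k_D\to\X^{k+1}_D$ is bounded for every $k$.
\end{lem}
\begin{proof}
Cover $D$ by finitely many charts, with a partition of unity $\chi_a$ near
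$D$. In each chart choose a small truncated cone $\Gamma$ such that
$(D\cap\supp\chi_a)+\Gamma+\Gamma$ lies in $D$ and in the chart. Let $T^j$ be
convolution with $\rho(x)\,x^j|x|^{-d}\omega(x/|x|)$. Here $\omega$ is smooth
with integral $1$ over the sphere, $\rho$ is a cutoff equal to $1$ near $0$,
and both are chosen so that the kernel is supported in $\Gamma$. The $T^j$ are
pseudodifferential operators of order $-1$. They commute with each other and
with the $\partial_i$, and $\partial_jT^j=1$ modulo a smoothing operator.

Given $f=(f_0,f_i)$ supported in $D\cap\supp\chi_a$, put
$F^j=-\frac12\gamma^{ji}f_i$ and define $(h,p)$ by
\begin{align*}
	(\det\gamma)^{1/2}(h^{ij}-\gamma^{ij}\tr h) &= -T^iT^jf_0, \\
	p^{jk} &= T^jF^k+T^kF^j-T^jT^k\partial_lF^l .
\end{align*}
Then $(h,p)$ is supported in $D$, and $\partial_kp^{jk}=F^j$ modulo smoothing.
Up to terms that map $\X^k$ to $\Y^{k+1}$,
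\[
	L(h,p)=\Big({-\partial_i\partial_j}
	\big[(\det\gamma)^{1/2}(h^{ij}-\gamma^{ij}\tr h)\big],\
	-2\gamma_{ij}\partial_kp^{jk}\Big).
\]
Summing over the partition of unity gives $S_0$ with $LS_0=1+R$, where $R$
maps $\Y^k_D$ to $\Y^{k+1}_D$.

The operator $1+R$ is Fredholm of index zero on each $\Y^k_D$. Its kernel and
the annihilator of its range consist of smooth sections, so they are
independent of $k$. It follows that $L\X^k_D$ is closed, that its annihilator
is $\K_D$, and that $\Y^k_D=L\X^k_D\oplus\psi(\K_D^*)$. By density, the range
of $1+R$ has a complement with a basis of the form $Lu_b+\psi(q_b)$, where
$u_b\in C_c^\infty(\Omega)$. Choose smooth functionals $\lambda_b$ dual to a
basis of $\ker(1+R)$. Then
\[
	A=1+R+\sum_b\big(Lu_b+\psi(q_b)\big)\lambda_b
\]
is invertible on each $\Y^k_D$, and $A^{-1}-1$ gains one derivative. Put
$S=(S_0+\sum_bu_b\lambda_b)A^{-1}$. Then $f-LSf\in\psi(\K_D^*)$, and pairing
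with $\K_D$ shows that $f-LSf=\Pi f$.
\end{proof}

Fix an integer $k_0>d/2+1$ and a compact neighborhood $D'$ of $D$ with smooth
boundary. From now on, unlabeled norms of data and sources are those of
$\X^{k_0}$ and $\Y^{k_0}$ over $D'$.

\begin{prop}\label{prp:reduction}
For sufficiently small $y\in\X^{k_0}(D')$, $e\in\Y^{k_0}_D$ and
$w\in\X^{k_0}_D\cap\ker L$, there are $z(y,e,w)\in\X^{k_0}_D$ and
$\kappa(y,e,w)\in\K_D^*$, depending smoothly on their arguments, such that
\begin{gather}
	\Phi(x_0+y+z)=\Phi(x_0+y)-e+\psi(\kappa), \label{eq:red} \\
	\|z\|\le C(\|e\|+\|w\|), \label{eq:zbound} \\
	\kappa(y,0,w)=2B(y,w)+Q(w)+O\big(\|w\|(\|y\|+\|w\|)^2\big).
		\label{eq:kappa}
\end{gather}
If $y,e,w$ are smooth sections, so is $z$. If they depend smoothly, in
$C^\infty$, on finitely many parameters, so does $z$.
\end{prop}
\begin{proof}
Put $z=w+Sf$, where $f\in\Y^{k_0}_D$ solves
\begin{equation}\label{eq:fixed}
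	f=-e-\big[\NL(y+w+Sf)-\NL(y)\big].
\end{equation}
The bracket is supported in $D$. The map $\NL\colon\X^{k_0}\to\Y^{k_0}$ is
smooth near $0$ and vanishes there to second order. So the right-hand side is
a contraction with constant $\frac12$ on a small ball, and its fixed point
depends smoothly on $(y,e,w)$. Moreover,
\[
	\|f\|\le C\big(\|e\|+\|w\|(\|y\|+\|w\|)\big).
\]
Since $Lz=f-\Pi f$, Equation~\eqref{eq:red} holds with
$\kappa=-\langle\cdot,f\rangle$. The bound on $f$ gives~\eqref{eq:zbound}, and
substituting it into~\eqref{eq:fixed} gives~\eqref{eq:kappa}.

It remains to prove regularity without shrinking the neighborhood at each
order. By~\eqref{eq:constraints},
\[
	\NL(h,p)=a(h)\cdot(\nabla^2h,\nabla p)+b(h,\nabla h,p),
\]
with smooth coefficient functions and $a(0)=0$. Take finitely many vector
fields that span $T\Sigma$ near $D$, and let $Z$ be a product of $k>k_0$
covariant derivatives along them. By Lemma~\ref{lem:inverse}, $ZS-S_0Z$ maps
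$\Y^{k-1}_D$ to $\X^0$. Let $y,e,w$ be smooth, and denote the right-hand side
of~\eqref{eq:fixed} by $G(f)$. In $ZG(f)$, the only term not controlled by
$\|f\|_{k-1}$ is the small coefficient $a$ multiplied by the top derivatives
of $S_0Zf$. The other terms are controlled because $H^{k-1}$ is an algebra.
The norm of $S_0\colon\Y^0\to\X^0$ does not depend on $k$. So, after shrinking
the neighborhood once,
\begin{equation}\label{eq:tame}
	\|ZG(f)\|_{L^2}\le\tfrac12\|Zf\|_{L^2}+C_k(\|f\|_{k-1})
\end{equation}
for all such $Z$, where $C_k$ is an increasing function depending on $y,e,w$.
By induction on $k$, the Picard iterates are bounded in every $\Y^k_D$. Their
limit is therefore smooth.

At this smooth solution, the derivative $G'$ satisfies~\eqref{eq:tame} with a
linear function $C_k$, and it has norm at most $\frac12$ on $\Y^{k_0}_D$. By
induction on $k$, the norm of $(G')^j$ on $\Y^k_D$ is $O((3/4)^j)$. Thus
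$1-G'$ is invertible on each $\Y^k_D$. The implicit function theorem in
$\Y^k_D$, together with uniqueness in $\Y^{k_0}_D$, gives smooth dependence on
parameters.
\end{proof}

\section{Computation of the tangent cone}\label{sec:comp}

\subsection{Charges of wave packets}\label{sec:packets}
For $(h,p)$ supported in $D$, expand~\eqref{eq:constraints} to second order
and integrate by parts. With $p$ divided by $(\det\gamma)^{1/2}$, the result
is
\begin{multline}\label{eq:Q}
	Q_\xi(h,p)=\int_D\Big[N\Big(|p|^2-\frac{(\tr p)^2}{d-1}
		+\tfrac14|\nabla h|^2-\tfrac12\nabla_kh_{ij}\nabla^ih^{jk} \\
	+\tfrac12\nabla_ih^{ij}\nabla_j\tr h-\tfrac14|\nabla\tr h|^2\Big)
		+p^{ij}\nabla_\beta h_{ij}+\cdots\Big]\d\vol .
\end{multline}
The omitted terms are bilinear in $h$ and $(h,\nabla h,p)$, with smooth
coefficients. In particular, $B$ extends to a bounded bilinear map on the
energy space $\X^{-1}_D=H^1_D\oplus L^2_D$.

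Let $\phi$ be a coordinate function on a small ball in $\Omega$, and let $a$
be a real smooth function compactly supported in that ball. We call the
functional
\begin{equation}\label{eq:packet}
	q(\xi)=\frac14\int a^2|\d\phi|\big(N|\d\phi|+\beta(\phi)\big)\,\d\vol,
	\qquad \xi\in\K_D,
\end{equation}
a \emph{packet charge}. If $\xi$ is not future causal on $D$, then $N<|\beta|$
at some interior point. Choosing $\d\phi$ opposite to $\beta$ there (or
arbitrarily, if $\beta=0$) and $a$ concentrated near that point gives a packet
charge with $q(\xi)<0$.

\begin{lem}\label{lem:packet}
For every packet charge $q$, there is a sequence $v_\lambda\in V_D$ that tends
weakly to $0$ in $\X^{-1}_D$ and satisfies $Q(v_\lambda)\to q$.
\end{lem}
\begin{proof}
Since $d\ge3$, there is on the ball a smooth symmetric tensor $\sigma$ with
$\tr\sigma=0$, $\sigma(\nabla\phi,\cdot)=0$ and $|\sigma|=1$. Define
$u_\lambda=(h,p)$ by
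\[
	h_{ij}=\lambda^{-1}a\,\sigma_{ij}\sin\lambda\phi, \qquad
	p^{ij}=\tfrac12(\det\gamma)^{1/2}|\d\phi|\,a\,\sigma^{ij}\cos\lambda\phi .
\]
As $\lambda\to\infty$, $u_\lambda\to0$ weakly in $\X^{-1}_D$ and $h\to0$
uniformly. By the conditions on $\sigma$, only the terms $N|p|^2$,
$\frac14N|\nabla h|^2$ and $p^{ij}\nabla_\beta h_{ij}$ of~\eqref{eq:Q} survive
in the limit. Their sum is
\[
	\tfrac12a^2|\d\phi|\big(N|\d\phi|+\beta(\phi)\big)\cos^2\lambda\phi+o(1).
\]
Hence $Q(u_\lambda)\to q$.

The same conditions show that $\tr h=0$ and that $\nabla^i\nabla^jh_{ij}$ and
$\nabla_jp^{ij}$ are bounded. So $Lu_\lambda$ is bounded in $L^2$. It also
tends to $0$ as a distribution, so by Rellich's theorem it tends to $0$ in
$\Y^{-1}_D$. Thus $v_\lambda=u_\lambda-SLu_\lambda$ belongs to $V_D$ and
differs from $u_\lambda$ by $o(1)$ in $\X^{-1}_D$.
\end{proof}

\begin{prop}\label{prp:regular}
(a) There is $v\in V_D$ such that $B(v,\cdot)\colon V_D\to\K_D^*$ is onto.

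(b) Let $u\in V_D$, let $W=\{v\in V_D\mid B(u,v)=0\}$, and let $\s$ be a
subspace of $\K_D$. Suppose there is $v_0\in W$ such that $Q_\xi(v_0)<0$ for
every non-zero $\xi\in\s$ that is future causal on $D$. Then the map
$W\to\s^*$ induced by $Q$ has a regular zero.
\end{prop}
\noindent
If $\s$ has no non-zero future causal element, the hypothesis of (b) holds
with $v_0=0$.
\begin{proof}
We begin with (b). The sequences of Lemma~\ref{lem:packet} can be taken in
$W$. Indeed, $B(u,v_\lambda)\to0$, so the component of $v_\lambda$ in a fixed
finite-dimensional complement of $W$ tends to $0$ and may be subtracted.

Put $q_0=Q(v_0)$. On each non-zero $\xi\in\s$, either $q_0$ or some packet
charge is negative. By compactness of the unit sphere of $\s$, finitely many
functionals $q_0,q_1,\dots,q_m$ suffice. Their restrictions to $\s$ lie in no
closed half-space through the origin, so their non-negative combinations fill
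$\s^*$. Writing $-\sum q_i$ as such a combination, we obtain $t_i>0$ with
$\sum t_i^2q_i=0$ in $\s^*$. This is a regular zero of the map
$t\mapsto\sum t_i^2q_i$.

Given $\eta>0$, choose $v_1,\dots,v_m\in W$ one after another, each far out in
the sequence associated with $q_i$. By weak convergence, we can arrange that
$|Q(v_i)-q_i|<\eta$ and $|B(v_i,v_j)|<\eta$ for $0\le j<i$. On bounded sets,
the map $t\mapsto Q(\sum t_iv_i)$ is then $O(\eta)$-close in $C^1$ to
$\sum t_i^2q_i$. For small $\eta$, it has a regular zero as a map into $\s^*$.

For (a), note that $\xi$ and $-\xi$ are both future causal only if $\xi=0$. So
there are packet charges $q_1,\dots,q_m$ that span $\K_D^*$. Choose $v_i$ as
above, with $u=0$. The derivative of $Q(\sum t_iv_i)$ at $t=(1,\dots,1)$ is
onto for small $\eta$, and $v=\sum v_i$ has the required property.
\end{proof}

\subsection{Causal Killing fields}\label{sec:causal}
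Wave packets cannot give a negative charge to a future causal Killing field.
On a compact Cauchy surface, there is another perturbation that can.

\begin{prop}\label{prp:static}
Suppose that $\Sigma$ is compact and that some non-zero element of $\K$ is
future causal on $\Sigma$. Then $\Lambda=0$, and $x_0$ is induced on a Cauchy
surface of a product $(\R\times F,-\d\tau^2+\gamma_F)$ with $F$ compact and
Ricci-flat. Moreover, there are $v_0\in V$ and linear functionals $c$ on $\K$
and $\ell$ on $V$ such that
\begin{equation}\label{eq:v0}
	B_\xi(v_0,w)=c(\xi)\,\ell(w), \qquad \ell(v_0)<0,
\end{equation}
and $c$ is positive on the non-zero future causal elements of $\K$.
\end{prop}
\begin{proof}
Let $\xi=N\nu+\beta$ be the given Killing field. Suppose that $N$ vanishes at
a point. Then so does $\xi$, and both $\nabla_v\xi$ and $-\nabla_v\xi$ are
future causal or zero for every $v$ tangent to $\Sigma$ there. So the
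antisymmetric tensor $\nabla\xi$ vanishes on a hyperplane and is therefore
zero, which forces $\xi=0$. Hence $N>0$ everywhere.

For a Killing field, $\mathrm{Ric}(\xi,\cdot)$ is the divergence of a
$2$-form, so its flux through the closed surface $\Sigma$ vanishes. This gives
$\Lambda\int N\,\d\vol=0$, and so $\Lambda=0$. Flowing $\Sigma$ along $\xi$
identifies a neighborhood of $\Sigma$ with a slab of
\[
	\hat M=\R\times\Sigma, \qquad
	\hat g=-N^2\d t^2+\gamma_{ij}(\d x^i+\beta^i\d t)(\d x^j+\beta^j\d t).
\]
By invariance in $t$, the whole of $\hat M$ is Ricci-flat. Causal curves have
bounded coordinate speed, so the levels of $t$ are Cauchy surfaces.

We claim that $\hat M$ contains a complete timelike line. Parametrize causal
geodesics by $t$ and identify those that differ by a translation in $t$. This
defines a flow on the compact space $\mathcal P$ of future causal vectors $w$
along $\Sigma$ with $\d t(w)=1$. The proper time per unit $t$ is the
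continuous function $\mu(w)=(-\hat g(w,w))^{1/2}$.

For each $j\in\mathbb N$, take a longest causal curve from $\{t=0\}$ to
$\{t=j\}$. It is a geodesic, and its length is at least $j\min N$, by
comparison with the curves normal to the slices. The time averages along these
geodesics have a subsequence converging to an invariant probability measure
$m$ on $\mathcal P$, with $\int\mu\,\d m\ge\min N>0$. By Poincar\'e
recurrence, there is $w\in\supp m$ that has $\mu(w)>0$ and is recurrent in
both time directions. The geodesic of $w$ is timelike, and by recurrence it
has infinite length in both directions. For any $T$, the point $w$ is a limit
of points of the longest curves at parameter distance more than $T$ from their
ends. By continuity of the Lorentzian distance, every segment of the geodesic
of $w$ is therefore maximizing. This proves the claim.

Galloway's splitting theorem~\cite{galloway} states that a connected globally
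hyperbolic spacetime of dimension at least $3$, which has
$\mathrm{Ric}(v,v)\ge0$ for timelike $v$ and contains a complete timelike
line, is isometric to $(\R\times F,-\d\tau^2+\gamma_F)$ with $F$ complete. It
applies to $\hat M$. Here $F$ is Ricci-flat, and it is compact because it is a
Cauchy surface.

By~\eqref{eq:taub}, we may compute $B$ on the slice $\tau=0$, where $\pi=0$.
The KID equations there say that $N$ is a constant $c(\xi)$ and that $\beta$
is Killing on $F$. Since $c(\xi)=-\hat g(\xi,\partial_\tau)$ everywhere, $c$
has the stated positivity. The homogeneous expansion
$v_0=(0,(\det\gamma_F)^{1/2}\gamma_F^{-1})$ solves the linearized constraints.
For $w=(h,p)$, Equation~\eqref{eq:constraints} gives
\[
	B_\xi(v_0,w)=-\frac{c(\xi)}{d-1}\int_F\tr p
		+\frac12\int_F\beta(\tr h)\,\d\vol .
\]
The last integral vanishes because $\beta$ is divergence free. This
proves~\eqref{eq:v0}, with $\ell(w)=-\frac1{d-1}\int_F\tr p$.
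\end{proof}

\subsection{Integrability}\label{sec:main}
\begin{thm}\label{thm:main}
Suppose either that $\Sigma$ is compact, or that no non-zero element of $\K$
is future causal on $\Sigma$. Let $u\in V$.

(a) $u$ is integrable if and only if $Q(u)=0$. The curve $x(\eps)$ can then be
chosen to be a smooth function of $|\eps|^{1/2}$ on each side of $0$.

(b) $u$ is smoothly integrable if and only if there are smooth compactly
supported $u_2,u_3$ with
\begin{equation}\label{eq:third}
	\Phi(x_0+\eps u+\eps^2u_2+\eps^3u_3)=O(\eps^4).
\end{equation}
\end{thm}
\begin{proof}
Necessity in (b) is Taylor's formula. In (a), write $x(\eps)=x_0+y$ with
$y/\eps\to u$. For $\xi\in\K$ we have
$0=\langle\xi,\NL(y)\rangle=\eps^2Q_\xi(u)+o(\eps^2)$, so $Q(u)=0$. We prove
sufficiency in four steps.

\emph{Choice of the domain.} If $\Sigma$ is compact, take $D=\Sigma$.
Otherwise, exhaust $\Sigma$ by domains $D_j$. The restriction maps
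$\K_{D_{j+1}}\to\K_{D_j}$ are injective, so they are eventually bijective, and
then $\K_{D_j}=\K$. The unit vectors of $\K$ that are future causal on $D_j$
form a decreasing sequence of compact sets with empty intersection. So we can
take $D=D_j$ such that $\K_D=\K$, no non-zero KID is future causal on $D$, and
$D$ contains the supports of $u$ and, in case (b), of $u_2$ and $u_3$.

\emph{A regular zero.} Put
\begin{equation}\label{eq:stab}
	\s=\{\xi\in\K\mid B_\xi(u,V_D)=0\}, \qquad
	W=\{v\in V_D\mid B(u,v)=0\}.
\end{equation}
The image of $B(u,\cdot)\colon V_D\to\K^*$ is the annihilator of $\s$. We
check the hypothesis of Proposition~\ref{prp:regular}(b). There is nothing to
check unless $\s$ contains a non-zero future causal $\xi$. In that case
$\Sigma$ is compact and Proposition~\ref{prp:static} applies. From
$0=B_\xi(u,v_0)=c(\xi)\ell(u)$ we get $\ell(u)=0$, and so $v_0\in W$
by~\eqref{eq:v0}. The charge $Q(v_0)=\ell(v_0)\,c$ has the required sign.
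Thus, in all cases, $Q\colon W\to\s^*$ has a regular zero.

It follows that, for any linear $l\colon W\to\K^*$ and any $q\in\K^*$, the map
\begin{equation}\label{eq:model}
	W\times V_D\ni(v,v')\mapsto Q(v)+l(v)+q+2B(u,v')\in\K^*
\end{equation}
has a regular zero. Indeed, as $r\to\infty$, $r^{-2}(Q(rv)+l(rv)+q)$ tends to
$Q(v)$ in $C^1$ on bounded finite-dimensional sets. So $Q+l+q$ has a regular
zero $v$ as a map into $\s^*$. Its value at $v$ annihilates $\s$ and can be
cancelled by a choice of $v'$. The derivative in $v'$ is onto the annihilator
of $\s$, so the full derivative is onto $\K^*$.

\emph{An approximate solution.} In case (b), put $\alpha=1$ and
$y(s)=su+s^2u_2+s^3u_3$. In case (a), put $\alpha=2$ and
$y(s)=s^2u-s^4S\Phi_2(u,u)$, and note that $\Pi\Phi_2(u,u)=0$ because
$Q(u)=0$. In both cases,
\[
	y(s)=s^\alpha u+O(s^{2\alpha}), \qquad
	e(s):=\Phi(x_0+y(s))=O(s^{2\alpha+2}),
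\]
and both are supported in $D$.

\emph{The exact solution.} We apply Proposition~\ref{prp:reduction} with these
$y$ and $e$, and with
\[
	w=s^{\alpha+1}v+s^{\alpha+2}v', \qquad v\in W,\quad v'\in V_D .
\]
Taylor expansion in $(e,w)$ gives
\[
	\kappa=A_0(y)e+A_1(y)w+A_2(y)(w,w)
		+O\big(\|e\|^2+\|e\|\|w\|+\|w\|^3\big).
\]
By~\eqref{eq:kappa}, $A_1(y)=2B(y,\cdot)+O(\|y\|^2)$ and $A_2(0)(w,w)=Q(w)$.
Thus $A_1(y(s))=2s^\alpha B(u,\cdot)+O(s^{2\alpha})$. Since $B(u,v)=0$ and
$3\alpha+1\ge2\alpha+2$, we obtain
\[
	\kappa=s^{2\alpha+2}\,\Psi(s,v,v'),
\]
where $\Psi$ is smooth on finite-dimensional subspaces and $\Psi(0,\cdot)$ has
the form~\eqref{eq:model}. The implicit function theorem at a regular zero of
$\Psi(0,\cdot)$ gives smooth curves $v(s),v'(s)$, in a finite-dimensional
subspace, along which $\kappa=0$. By~\eqref{eq:red} and~\eqref{eq:zbound},
\begin{equation}\label{eq:curve}
	x_0+y(s)+z=x_0+s^\alpha u+O(s^{\alpha+1})
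\end{equation}
is a smooth curve of vacuum data, equal to $x_0$ outside $D$.

For $\alpha=1$ this proves (b). For $\alpha=2$, set $s=\eps^{1/2}$ when
$\eps\ge0$, and use the curve constructed for $-u$, with $s=|\eps|^{1/2}$,
when $\eps\le0$. The two halves join to a $C^1$ curve with derivative $u$ at
$0$. This proves (a).
\end{proof}

\begin{rem}\label{rem:cubic}
When $Q(u)=0$, condition~\eqref{eq:third} amounts to at most $\dim\s$ scalar
equations. Indeed, $u_3$ exists exactly when the cubic source has zero charge,
and adding $v\in V_D$ to $u_2$ changes that charge by $2B(u,v)$. In
particular, the condition is automatic when $\s=0$.

Removing it in all dimensions would have a Riemannian consequence. On a
product $\R\times F$, take $u=(h,0)$ with $h$ an infinitesimal Ricci-flat
deformation of $\gamma_F$. Then $Q(u)=0$, and the $\partial_\tau$ component of
the cubic charge is, up to sign, the cubic term of the total scalar curvature
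along $h$. This is Koiso's obstruction~\cite{koiso}. As far as we know, it is
an open problem whether it can be non-zero for a compact Ricci-flat metric.
\end{rem}

\section{Notes and generalizations}\label{sec:notes}

\subsection{Gluing}\label{sec:glue}
The local deformation theorems of~\cite{cs,cd} solve the constraints exactly
when $\K_D=0$, and otherwise only modulo a space of dimension $\dim\K_D$. The
next theorem shows that this loss can occur only in the presence of a causal
Killing field.

\begin{thm}\label{thm:glue}
Let $D$ be a domain on which no non-zero element of $\K_D$ is future causal.
There are $\delta_0,C>0$ with the following property. Let $y$ be smooth on
$D'$, let $e$ be smooth and supported in $D$, and suppose that
$\delta=\|y\|+\|e\|<\delta_0$. Then there is a smooth $z$ supported in $D$
such that
\[
	\Phi(x_0+y+z)=\Phi(x_0+y)-e, \qquad \|z\|\le C\delta^{1/2}.
\]
\end{thm}
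\begin{proof}
We may assume $\delta>0$. Proposition~\ref{prp:regular}(b), with $u=0$ and
$\s=\K_D$, gives a regular zero of $Q$. Let $v$ range over a bounded
neighborhood of it in a finite-dimensional subspace of $V_D$ on which it is
still regular. Since $\kappa$ is smooth, \eqref{eq:kappa} gives
\[
	r^{-2}\kappa(y,e,rv)=Q(v)+O(r+\delta/r^2).
\]
Take $r=C_1\delta^{1/2}$, first with $C_1$ large and then with $\delta_0$
small. The left-hand side then has a zero $v$, and $z=z(y,e,rv)$ has the
required properties by Proposition~\ref{prp:reduction}.
\end{proof}

\begin{cor}\label{cor:glue}
Let $D$ be as in Theorem~\ref{thm:glue}, and let $\chi\in C^\infty(D')$ have
$\supp\d\chi\subset\Omega$ and take only the values $0$ and $1$ outside
$\supp\d\chi$. If $x_1,x_2$ are vacuum data on $D'$ sufficiently close to
$x_0$ in $\X^{k_0}$, then there are vacuum data on $D'$ that equal
$\chi x_1+(1-\chi)x_2$ outside $D$.
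\end{cor}
\begin{proof}
Take $x_0+y=\chi x_1+(1-\chi)x_2$ and $e=\Phi(x_0+y)$.
\end{proof}

The hypothesis on $D$ holds if a scalar curvature invariant of $g$ has
timelike gradient at a point of $\Omega$. Near that point, all Killing fields
are tangent to the spacelike level sets of the invariant, so a future causal
one vanishes on an open subset of $\Omega$ and is zero. This covers every
domain in a non-flat Kasner spacetime, and every domain in a subextremal Kerr
spacetime that meets the region $r_-<r<r_+$. Across a spacelike shell meeting
that region, any data close to Kerr can therefore be glued to any prescribed
nearby Kerr data, whether the mass goes up or down.

The hypothesis cannot simply be dropped. For a ball in the flat slice of
four-dimensional Minkowski space, take $y=0$ and $e=(e_0,0)$ with $e_0\ge0$
not identically zero. The conclusion of Theorem~\ref{thm:glue} would give
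non-vacuum data that satisfy the dominant energy condition and are flat
outside a compact set. This contradicts the rigidity part of the positive mass
theorem~\cite{sy}.

\subsection{The Killing sheaf of a generic background}\label{sec:generic}
Here we write $\K_D(x)$ for the space of KIDs of the data $x$ on $D$.

\begin{lem}\label{lem:break}
(a) If $\K_D(x_0)=0$, then $\K_D(x)=0$ for all vacuum data $x$ close to $x_0$.

(b) Let $v\in V_D$ be such that $B(v,\cdot)\colon V_D\to\K_D(x_0)^*$ is onto.
If $x(s)=x_0+s^\alpha v+O(s^{\alpha+1})$ is a smooth curve of vacuum data,
with $\alpha\ge1$, then $\K_D(x(s))=0$ for small $s\ne0$.
\end{lem}
\begin{proof}
Suppose that $x_j\to x_0$ and that $\xi_j\in\K_D(x_j)$ has norm $1$ in
$(\Y^{k_0}_D)^*$. Let $L_j$ be the derivative of $\Phi$ at $x_j$. Then $\xi_j$
annihilates the range of $L_jS=1-\Pi+o(1)$, so $\xi_j=\Pi^*\xi_j+o(1)$. The
range of $\Pi^*$ is the finite-dimensional space $\K_D(x_0)$. Hence a
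subsequence converges in norm to a non-zero $\xi\in\K_D(x_0)$. This proves
(a). In (b), take $x_j=x(s_j)$ with $0\ne s_j\to0$. For $w\in V_D$,
\[
	0=s_j^{-\alpha}\langle\xi_j,L_jw\rangle\longrightarrow2B_\xi(v,w).
\]
So $B_\xi(v,\cdot)=0$, which contradicts the hypothesis on $v$.
\end{proof}

\begin{thm}\label{thm:generic}
Let $\Sigma$ be a closed connected manifold of dimension $d\ge3$, let
$\Lambda\in\R$, and let $\mathcal S$ be the space of vacuum data on $\Sigma$
with the $C^\infty$ topology.

(a) For each domain $D\subseteq\Sigma$, the data with $\K_D(x)=0$ form an open
dense subset of $\mathcal S$.

(b) For all $x$ in a dense $G_\delta$ subset of $\mathcal S$, the maximal
globally hyperbolic development of $x$ has no non-zero Killing field on any
open subset.
\end{thm}
\begin{proof}
Openness in (a) is Lemma~\ref{lem:break}(a). For density, first let $D=\Sigma$
and $x_0\in\mathcal S$. By Propositions~\ref{prp:regular}(b)
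and~\ref{prp:static}, with $u=0$ and $\s=\K$, the map $Q$ has a regular zero
$v$. Theorem~\ref{thm:main} gives a curve~\eqref{eq:curve} with $u=v$, and
Lemma~\ref{lem:break}(b) shows that its points near $x_0$, other than $x_0$,
have no KIDs.

For a general $D$, we may therefore assume that $x_0$ has no KIDs on $\Sigma$.
Choose $v\in V_D$ by Proposition~\ref{prp:regular}(a). It is integrable on
$\Sigma$, since $\K=0$. Lemma~\ref{lem:break}(b), applied on $D$, completes
the proof of (a).

For (b) we use Cauchy stability~\cite[Ch.15]{ringstrom}: if data converge in
$C^\infty$, their developments converge in $C^\infty$, after suitable
identifications, on each compact slab of the limiting development. Let
$\exp_x$ be the normal exponential map of $\Sigma$ in the development of $x$.
Take a countable base of $\R\times\Sigma$ consisting of sets $U=I\times U'$,
with $I$ a bounded interval and $U'$ a coordinate ball. Let
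$O_U\subseteq\mathcal S$ be the set of $x$ for which $\exp_x$ is defined and
is an immersion on $\overline U$. It is open, and on it the pulled back metric
on $U$ depends continuously on $x$. Let $O'_U\subseteq O_U$ be the subset on
which this metric has no non-zero Killing field.

The set $O'_U$ is open. Indeed, the $1$-jet of a Killing field satisfies a
linear ordinary differential equation along curves. So Killing fields of
converging metrics, normalized by their $1$-jets at a point, subconverge to a
non-zero Killing field.

The set $O'_U$ is also dense in $O_U$. Given $x\in O_U$, choose an open subset
$U_0\subset U$ on which $\exp_x$ is an embedding. Choose a smooth spacelike
Cauchy surface $\Sigma'$ that meets $\exp_x(U_0)$, and a small closed ball
$D\subset\Sigma'\cap\exp_x(U_0)$. By (a), the data on $\Sigma'$ are a limit of
vacuum data without KIDs on $D$. By Cauchy stability, their developments
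induce data $x_j\to x$ on $\Sigma$. For large $j$, we have $x_j\in O_U$, and
$D$ lies in the diffeomorphic image under $\exp_{x_j}$ of an open subset of
$U$. A Killing field on $U$ then restricts to a KID on $D$. It vanishes on
this hypersurface, so it is zero. Thus $x_j\in O'_U$.

The space $\mathcal S$ is completely metrizable, being closed in an open
subset of a Fr\'echet space. So the intersection of the open dense sets
$O'_U\cup(\mathcal S\setminus\overline{O_U})$ is a dense $G_\delta$. Let $x$
belong to it. The map $\exp_x$ is onto, because every point of the development
is joined to the compact surface $\Sigma$ by a longest geodesic. By Sard's
theorem, any non-empty open subset of the development contains $\exp_x(U)$ for
some $U$ with $x\in O_U$. Then $x\in O'_U$. A Killing field on a connected
open set therefore vanishes on an open subset, and so it is zero.
\end{proof}

\section{Discussion}\label{sec:discuss}
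On a spatially compact Einstein spacetime, the tangent cone of the space of
solutions is cut out by a single cohomology class, the Taub charge
(Theorem~\ref{thm:main}). This holds without any assumption on the slicing,
the cosmological constant or the isometry group. The same mechanism removes
the obstruction to local gluing from every domain without a causal Killing
field (Theorem~\ref{thm:glue}). It also shows that the Killing sheaf, and with
it the sheaf cohomology studied in~\cite{kh-causal,kh-calabi}, vanishes on a
generic spatially compact background (Theorem~\ref{thm:generic}).

Three questions are left open. First, we do not know an example in which the
Taub charge vanishes and the third order condition~\eqref{eq:third} fails.
Second, we have determined the tangent cone, but have not shown that the
solution space is locally homeomorphic to it, as it is under the hypotheses
of~\cite{amm}. Third, on a non-compact Cauchy surface with a future causal
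Killing field, Theorem~\ref{thm:main} makes no assertion. There, short waves
carry energy of only one sign, and we expect the answer to depend on positive
mass theorems.

\end{document}
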